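\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Trapping and the magnetic dichotomy]{The Optimal Order of Trapping in the Dichotomy\\ for the Magnetic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Czubak, Miller and Roudenko proved a dichotomy below the ground state for the focusing intercritical magnetic NLS in dimensions $n\ge3$. Its blow-up half requires a small trapping component and finite variance. We show that smallness is necessary. The best constant is comparable to the critical exponent $s_c$, uniformly in the dimension and the power, and is asymptotic to $2s_c$ as $n\to\infty$. We also remove finite variance, for all $0<s_c<1$, when the field is bounded outside a ball.
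\end{abstract}

\maketitle

\section{Introduction}
This article asks how strong a magnetic field must be to prevent the collapse of solutions to the focusing nonlinear Schr\"odinger equation (NLS). The reference point is the standard equation
\[
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad (x,t)\in\R^n\times\R,
\]
in the intercritical range
\[
0<s_c=\frac n2-\frac2{p-1}<1 .
\]
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$. Below the mass-energy of $Q$, Holmer and Roudenko \cite{HR07} divided the data into two invariant classes according to the size of the gradient. Solutions in the first class are global, and those in the second blow up if their variance is finite. For infinite variance, blow-up or unbounded growth was proved in \cite{HR10,DWZ}. Finite time blow-up, conjectured in \cite{HR10}, was recently obtained for the 3D cubic equation by Yang \cite{Yang}, and for $0<s_c\le\frac12$ in \cite{Half}.

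A magnetic field adds a term to the virial identity, which involves the \emph{trapping component} of the field \cite{FV}. Blow-up for constant fields is studied by Gon\c calves Ribeiro \cite{GR}, Kieffer and Loss \cite{KL}, and Dinh \cite{Dinh}. Garcia \cite{Garcia} treats fields whose trapping component vanishes. The work closest to ours is that of Czubak, Miller and Roudenko \cite{CMR}, who extend the dichotomy to fields with a small trapping component, for data of finite variance.

Our aim is to decide which of these two hypotheses is needed. We show that the first is, and we determine how small the trapping component has to be. The second is not needed for fields that are bounded near infinity.

\subsection{Main Results}
Let $n\ge3$ and $A\in L^2_{\rm loc}(\R^n;\R^n)$. Put $D_k=\partial_k+iA_k$, $\nabla_A=(D_1,\dots,D_n)$ and $\Delta_A=D_kD_k$, with summation over repeated indices. We study
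\begin{equation}\label{eq}
i\partial_tu+\Delta_Au=-|u|^{p-1}u,\qquad u(0)=u_0\in H^1_A=\{f\in L^2:\nabla_Af\in L^2\}.
\end{equation}
The mass and energy are
\[
M[u]=\norm u_2^2,\qquad E_A[u]=\tfrac12\norm{\nabla_Au}_2^2-\tfrac1{p+1}\norm u_{p+1}^{p+1}.
\]
The field and its trapping component are $F_{kl}=\partial_kA_l-\partial_lA_k$ and $(B_\tau)_l=\frac{x_k}{|x|}F_{kl}$. For $u_0\ne0$, the ground state thresholds are
\[
E_*=E_0[Q]\Big(\frac{M[Q]}{M[u_0]}\Big)^{\frac{1-s_c}{s_c}},\qquad
K_*=\norm{\nabla Q}_2^2\Big(\frac{M[Q]}{M[u_0]}\Big)^{\frac{1-s_c}{s_c}} .
\]
As in \cite{CMR}, we assume a satisfactory local theory. Section \ref{S:local} lists the properties meant by this.

\begin{thm}\label{main}
Let $n\ge3$, $0<s_c<1$, and let $A$ induce a satisfactory local theory. Suppose $0\neq u_0\in H^1_A$ and $E_A[u_0]<E_*$.
\begin{itemize}
\item If $\norm{\nabla_Au_0}_2^2<K_*$, then $u$ is global and $\norm{\nabla_Au(t)}_2^2<K_*$ for all $t$.
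\item If $\norm{\nabla_Au_0}_2^2>K_*$, then $\norm{\nabla_Au(t)}_2^2>K_*$ as long as $u$ exists. Assume further that
\begin{equation}\label{small}
\norm{|x|^2B_\tau}_\infty\le\frac{2s_c(n-2)}{\sqrt{n^2-4s_c^2}},
\end{equation}
and that either $F$ is bounded outside a ball or $|x|u_0\in L^2$. Then $u$ blows up in finite time in both time directions.
\end{itemize}
\end{thm}

\begin{remark}
The global existence and invariance statements are those of \cite[Theorem 1.3]{CMR}. Blow-up is proved there for finite variance and $\norm{|x|^2B_\tau}_\infty<C_\tau$, with an explicit $C_\tau\le\frac{s_c(n-2)}{2(n-2s_c)}$. The constant in \eqref{small} is larger by a factor of at least $4\big(\frac{n-2s_c}{n+2s_c}\big)^{1/2}>\frac4{\sqrt5}$.
\end{remark}

The next theorem shows that there is little room to improve \eqref{small}.

\begin{thm}\label{sharp}
There is an absolute constant $C$ with the following property. For all $n\ge3$ and $0<s_c<1$ there is a divergence free $A\in C_c^\infty(\R^n;\R^n)$ with
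\[
\norm{|x|^2B_\tau}_\infty\le2s_c\Big(1+C\Big(\frac{\log n}n\Big)^{2/3}\Big)
\]
for which \eqref{eq} has a standing wave $e^{i\omega t}U$ with finite variance and $E_A[U]<0$.
\end{thm}

\begin{remark}
Data of negative energy belong to the second case of Theorem \ref{main}. So the best constant $C_\tau^*$ for which the theorem of \cite{CMR} holds satisfies
\[
1-\frac2n\le\frac{C^*_\tau}{2s_c}\le1+C\Big(\frac{\log n}n\Big)^{2/3}.
\]
We do not determine its exact value in a fixed dimension.
\end{remark}

The proof of Theorem \ref{main} also gives a result for bounded fields of any size and without decay, constant fields included.

\begin{cor}\label{bounded}
Let $n\ge3$, $0<s_c<1$, and let $A$ induce a satisfactory local theory, with $F\in L^\infty$. For each $M_0>0$ there is $C_0=C_0(n,p,\norm F_\infty,M_0)$ such that $u$ blows up in finite time in both directions whenever
\[
0<M[u_0]\le M_0,\qquad E_A[u_0]\le0,\qquad |E_A[u_0]|+M[u_0]^{-1}\ge C_0 .
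\]
\end{cor}

By Theorem \ref{sharp}, the last condition cannot be dropped.

Section \ref{S:2} fixes notation. Section \ref{S:3} contains a bound for the trapping term and a lower bound for the time averaged energy. Theorem \ref{main} and Corollary \ref{bounded} are proved in Section \ref{S:4}, and Theorem \ref{sharp} in Section \ref{S:5}. One three dimensional construction is deferred to Appendix \ref{app}.

\section{Preliminaries}\label{S:2}
We write $s=s_c$ and
\[
\alpha=\frac{n(p-1)}4=\frac n{n-2s}\in(1,3),\qquad a=\frac2{p-1}=\frac n2-s.
\]
The uncentered Hardy--Littlewood maximal operator in space is denoted by $\mathsf M$.

\subsection{Densities}
Set
\begin{gather*}
\rho=|u|^2,\qquad j=\im(\bar u\nabla_Au),\qquad \mu=|\nabla_Au|^2,\qquad \nu=\tfrac2{p+1}|u|^{p+1},\\
S_{kl}=\re(D_ku\,\overline{D_lu})-\tfrac\alpha n\nu\,\delta_{kl},\\
K[u]=\int\mu,\qquad N[u]=\int\nu,\qquad T[u]=-\int|x|B_\tau\cdot j .
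\end{gather*}
Thus $2E_A=K-N$. Let $\xi=\frac{\bar u}{|u|}\nabla_Au$, with $\xi=0$ where $u=0$. Almost everywhere (see \cite[Lemma 3.1]{CMR}),
\begin{equation}\label{xi}
|\xi|^2=\mu,\qquad \nabla|u|=\re\xi,\qquad j=|u|\im\xi .
\end{equation}

\subsection{Gagliardo--Nirenberg Inequality}
The Pohozaev identities for $Q$ give $2\alpha E_*=(\alpha-1)K_*$. The sharp Gagliardo--Nirenberg inequality \cite{W} takes the form
\begin{equation}\label{GN}
N[v]\le\frac{K_*}\alpha\Big(\frac{\norm{\nabla|v|}_2^2}{K_*}\Big)^\alpha\qquad\text{if }M[v]\le M[u_0].
\end{equation}
In particular, $E_A[u_0]\le0$ implies $K[u_0]>K_*$.

\subsection{Local Theory and Virial Identities}\label{S:local}
By a satisfactory local theory we mean the following. Each $u_0\in H^1_A$ has a maximal solution, continuous in $H^1_A$, which conserves mass and energy. The quantity $K(t)=K[u(t)]$ is unbounded near any finite endpoint of the lifespan. The solution satisfies $\partial_t\rho+2\dv j=0$ and
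\begin{equation}\label{mom}
\frac12\frac d{dt}\int X\cdot j=\int\partial_lX_k\,S_{kl}+\frac14\int\nabla\dv X\cdot\nabla\rho-\int X_kF_{kl}j_l
\end{equation}
for all $X\in C_c^\infty$ such that $|x|X_kF_{kl}$ is bounded. Finally, finite variance persists, and then the virial identity of \cite{FV,Garcia} holds:
\begin{equation}\label{vir}
\frac18\frac{d^2}{dt^2}\int|x|^2\rho=2\alpha E_A[u]-(\alpha-1)K[u]+T[u].
\end{equation}
For $A\in C_c^\infty$ and for constant fields the local theory is classical \cite{CE,dB}, and the identities follow by the usual regularization. For data of finite variance we do not use \eqref{mom}.

\section{Main Lemmas}\label{S:3}

\subsection{Bound for the Trapping Term}
The first lemma sharpens the argument of \cite[Section 3]{CMR}. The idea of bounding the remainder in Kato's inequality by the square of $K-K_*$ comes from there.

\begin{lemma}[Trapping Bound]\label{trap}
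Assume \eqref{small}, and let $\beta=(2\alpha-1)^{-1/2}<1$. Then
\[
|T[v]|\le\beta(\alpha-1)K[v]\qquad\text{for all }v\in H^1_A.
\]
If also $M[v]\le M[u_0]$, $E_A[v]\le E_*$ and $N[v]\ge K_*/\alpha$, then
\[
|T[v]|\le(\alpha-1)(K[v]-K_*).
\]
\end{lemma}

\begin{proof}
The right side of \eqref{small} equals $(n-2)(\alpha-1)\beta$. Write $\norm{\nabla|v|}_2^2=(1+h)K_*$ and $K[v]=(1+h+y)K_*$. By \eqref{xi} and Hardy's inequality for $|v|$,
\[
|T[v]|\le2\beta(\alpha-1)K_*\sqrt{(1+h)y}.
\]
This gives the first claim.

Under the further hypotheses, \eqref{GN} gives $h\ge0$ and $y\le\frac{(1+h)^\alpha-1}\alpha-h$. Let $c=\frac{\alpha-1}2$. Since $(1+t)^{\alpha-2}\le1+2ct$ for $t\ge0$, Taylor's formula yields
\[
y\le ch^2+\tfrac23c^2h^3\le c(h+ch^2)^2 .
\]
Hence $y\le c(h+y)^2$, both when $y\le ch^2$ and when $y>ch^2$. Therefore
\[
4(1+h)y\le(1+4c)(h+y)^2=\beta^{-2}(h+y)^2,
\]
which is the second claim.
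\end{proof}

\subsection{Averaged Energy Lemma}
Put $\gamma=\alpha$ if $s\le\frac12$, and fix $\gamma\in(1,\frac{n-1}{n-2s})$ if $s>\frac12$. In both cases $\gamma>1$. The next lemma says that, on average in time, a region with a bounded field and relatively little mass cannot hold negative energy.

\begin{lemma}[Averaged Energy Lemma]\label{avg}
Given $\e>0$ and $F_0\ge0$, the following holds for all sufficiently small $\eta>0$. Let $u$ be a solution on a compact interval $I$ with $|I|\le3$. Let $0<h\le1$ and $R\ge1/\eta$. Let $\chi(t)$ and $\phi(x)$ take values in $[0,1]$, with $\chi$ Lipschitz, $\phi$ smooth, and
\[
|\chi'|\le h^{-1},\qquad|\nabla\phi|\le R^{-1},\qquad|\nabla^2\phi|\le R^{-2}.
\]
Assume that $I$ contains the $h$-neighborhood of the support of $\chi$, and that $|F|\le F_0$ on the $R$-neighborhood $\mathcal O$ of the support of $\phi$. Suppose $m,\K>0$ satisfy
\begin{equation}\label{hyp}
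\sup_I\int_{\mathcal O}\rho\le m,\qquad\int_I(K+N)\,dt\le\K,\qquad mR^2\le\eta h^2\K,\qquad\K\le\eta R^{3-s}.
\end{equation}
Then
\[
\iint\chi\phi^2(\gamma\nu-\mu)\,dx\,dt\le\e\K .
\]
\end{lemma}

It suffices to take $\e$ small and to obtain the bound $C\e\K$ with $C$ independent of $\e$. The two ranges of $s$ need different arguments.

\subsection{Proof of Lemma \ref{avg} for $s\le\frac12$}
The multiplier below is a slope-constrained projection, averaged logarithmically in a parameter. These two devices are used for $A=0$ in \cite{Half}, and we claim no novelty for them. We need a localized, gauge covariant version, so we give the details. From \eqref{hyp},
\begin{equation}\label{cons}
m\le\eta\K,\qquad m\le\eta^2R,\qquad\frac Rh\int_I\sqrt{mK}\,dt\le\sqrt{3\eta}\,\K .
\end{equation}

Write $x=(y,x')\in\R\times\R^{n-1}$ and set
\[
f=\int\phi^2\rho\,dx',\qquad g=\sqrt f,\qquad H=\int_{-\infty}^yf,\qquad q=\int\phi^2j_1\,dx'.
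\]
Then $\norm f_1\le m$ and $\norm{g'}_2^2\le\norm{\nabla|\phi u|}_2^2\le2(K+m)$. By the trace inequality for $|u|$, both $q$ and $\int\phi^2\partial_1\rho\,dx'$ are continuous in time with values in $L^1\cap L^2$.

Let $z=|\phi u|$. Since $s\le\frac12$, we have $z^{p+1}\le z^2+z^{2+4/(n-1)}$. Also $\phi^2\nu\le\e\nu+C_\e z^{p+1}$. The Gagliardo--Nirenberg inequality on $\R^{n-1}$ gives
\[
\int z^{2+4/(n-1)}dx'\le Cf^{2/(n-1)}\int|\nabla z|^2dx'.
\]
So we can fix $L_1=L_1(\e)>0$ such that
\begin{equation}\label{low}
\int_{\{f(y)<L_1\}}\phi^2\nu\,dx\le\e(K+N)+C_\e m .
\end{equation}
Put $L_0=e^{-1/\e}L_1$ and $\delta=m/(L_0R)$. By \eqref{cons}, we may assume $\delta\le\e$.

\smallskip\noindent\textbf{Step 1: The multiplier.}
For $l,r>0$, let $f_{l,r}(y)$ be the average of $f$ against the tent function with support $[y-l,y+r]$ and peak at $y$. Put $f^*=\sup_{l,r}f_{l,r}$. Then $f\le f^*$ and $\mathsf Mf\le4f^*$.

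For $L\in[L_0,L_1]$ choose $\Phi$ with $\Phi''=1-f/L$, and let $\Psi_L\ge0$ be $\Phi$ minus its convex envelope. Since $f$ is continuous and vanishes at infinity, $\Psi_L$ is $C^{1,1}$ and compactly supported. We have $\Psi_L(y)>0$ exactly when $\Phi(y)$ lies above some chord, that is, when $f^*(y)>L$. On each component of $\{\Psi_L>0\}$ we have $\Psi_L''=1-f/L$, and $\Psi_L'$ vanishes at the endpoints. Hence $|\{\Psi_L>0\}|\le m/L$. Define
\[
X_L=\frac HL+\Psi_L',\qquad X=\e\int_{L_0}^{L_1}X_L\,\frac{dL}L .
\]
Then $X_L'=1$ on $\{f^*>L\}$ and $X_L'=f/L\le1$ almost everywhere else. Therefore
\begin{equation}\label{Xb}
0\le X\le\delta R,\qquad0\le X'\le1,\qquad X'=1\ \text{ where }f\ge L_1 .
\end{equation}

The derivative $f_{l,r}'(y)$ is $\frac2{l+r}$ times the difference of the means of $f$ over $[y,y+r]$ and $[y-l,y]$. Since $|g(y')-g(y)|\le|y'-y|\,\mathsf Mg'(y)$, we get $|f_{l,r}'|\le C\sqrt{f^*}\,\mathsf Mg'$. Thus $f^*$ is locally absolutely continuous, and its derivative obeys the same bound. With $\hat f=\min(\max(f^*,L_0),L_1)$,
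\[
X'=\e\Big(\log\frac{\hat f}{L_0}+\frac f{\hat f}-\frac f{L_1}\Big),\qquad
X''=\e\Big(\frac{\hat f'}{\hat f}\Big(1-\frac f{\hat f}\Big)+f'\Big(\frac1{\hat f}-\frac1{L_1}\Big)\Big).
\]
The last expression vanishes a.e.\ on $\{f^*\ge L_1\}$, and $f\le\hat f$ elsewhere. The maximal theorem gives
\begin{equation}\label{X2}
\norm{gX''}_2\le C\e\norm{g'}_2,\qquad\norm{X''}_2\le C_\e\norm{g'}_2 .
\end{equation}

\smallskip\noindent\textbf{Step 2: Dependence on time.}
Let $[\,\cdot\,]$ denote the increment from $t$ to $t+\tau$. Let $\bar q$ be the mean of $q$, and $\bar K$ the maximum of $K$, over this time interval. The continuity equation gives
\[
[H]=\tau(-2\bar q+e),\qquad\norm e_\infty\le4\sqrt{m\bar K}/R .
\]
Let $\mathcal E$ be the set where $\Psi_L>0$ at one of the two times, so $|\mathcal E|\le2m/L$. Since $X_L'$ takes its largest possible value wherever $\Psi_L>0$, we have $[\Psi_L][X_L']\ge0$. Hence $\int[\Psi_L'][X_L]\le0$, and so
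\[
L\int_{\mathcal E}[X_L]^2\le\int_{\mathcal E}[H][X_L].
\]
Outside $\mathcal E$ we have $[X_L]=[H]/L$. It follows that $[X_L]=O(\tau)$ in $L^2+L^\infty$. Completing the square on $\mathcal E$, we also obtain
\begin{equation}\label{time}
\frac1\tau\int\bar q\,[X_L]\le\frac{\norm e_\infty^2|\mathcal E|}{8L}+\frac{\norm e_\infty\norm{\bar q}_1}L\le C\delta\bar K .
\end{equation}

\smallskip\noindent\textbf{Step 3: Conclusion.}
Let $\Pi(t)=\int Xq\,dy$. Then $|\Pi|\le R\sqrt{mK}$ and, uniformly in $t$,
\[
[\Pi]=\int X(t)[q]+\int\bar q\,[X]+o(\tau).
\]
To the first term we apply \eqref{mom} with the vector field $\phi^2X(t,y)e_1$, frozen at time $t$. This field is admissible by truncation and mollification, in view of \eqref{Xb} and \eqref{X2}. In particular $\Pi$ is Lipschitz.

The term containing $X''$ is at most $\norm{gX''}_2\sqrt K\le C\e(K+m)$. The terms in which $\phi$ is differentiated are at most $C\delta(K+N)+C\sqrt{mK}/R$. The magnetic term is at most $CF_0R\sqrt{mK}$. Together with \eqref{low}, \eqref{Xb} and \eqref{time}, this gives, for a.e.\ $t$,
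\[
\tfrac12\Pi'\le\int\phi^2\Big(|D_1u|^2-\frac\alpha n\nu\Big)+C\e(K+N)+C_\e m+C(1+F_0)R\sqrt{mK}.
\]
Multiply by $\chi$, integrate by parts in time, and use \eqref{cons}. For small $\eta$ we find
\[
\iint\chi\phi^2\Big(\frac\alpha n\nu-|D_1u|^2\Big)\le C\e\K .
\]
Summing over the $n$ coordinate directions finishes the proof.\qed

\subsection{Proof of Lemma \ref{avg} for $s>\frac12$}
Where $\mu<\gamma\nu$ on average, the averaged tensor $S$ has two negative eigenvalues. A divergence free matrix measure of rank at least two has dimension at least two \cite{ADHR,AR}. We prove a quantitative form of this principle for \eqref{mom}. We then compare it with the fact that the potential energy concentrates at the rate $r^{2s}$, and $2s<2$.

Identify densities with measures on space-time, and put $w=\mu+\nu$. Take $\e<1/n$ and set
\[
d=\frac{3+s}2\in(2s,2),\qquad\e_0=\frac{2-d}8,\qquad\kappa=\frac{\e\e_0}{4(n+1)} .
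\]
We will choose an integer $b\ge4/\kappa$, then an integer $J$, and finally $\eta$.

\smallskip\noindent\textbf{Step 1: Stopping time.}
Let $\ell_k=\e Rb^{-k}$. Choose $v\in[R/h,bR/h)$ such that $\ell_{k_0}=1/v$ for an integer $k_0\ge1$, and put $\delta_k=\min(\ell_k/v,\ell_k^2)$. Then
\begin{equation}\label{vm}
\delta_0\le\e h,\qquad v^2m\le b^2\eta\K .
\end{equation}
Consider nested grids of half-open boxes, those of generation $k\ge0$ having duration $\delta_k$ and spatial side $\ell_k$. A common translation of the grids will be chosen in Step 3. Let $P_k(z)$ be the box of generation $k$ containing $z$. The \emph{core} of a box is the part corresponding to $[\kappa,1-\kappa]^{n+1}$ when the box is rescaled to the unit cube.

Let $\Omega\subset I\times\mathcal O$ be the union of the boxes of generation $0$ that meet the support of $\chi\phi^2$. For a box $P\subset\Omega$ of generation $k$, put
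\[
\mathcal D(P)=w(P)+(\ell_k/\delta_k)^2\rho(P).
\]
For small $\eta$ we have $\mathcal D(P)\le2\K$ in generation $0$. Every child $P'$ of $P$ satisfies $\mathcal D(P')\le b^2\mathcal D(P)$.

Call $P$ \emph{tense} if $\mu(P)<\gamma\nu(P)$. Let $\mathcal T$ be the set of $z\in\Omega$ for which every $P_k(z)$ is tense. The set $\Omega\setminus\mathcal T$ is a disjoint union of boxes that are not tense, and $\chi\phi^2$ oscillates by at most $C\e$ on each box of generation $0$. Hence
\[
\iint\chi\phi^2(\gamma\nu-\mu)\le C\e\K+\gamma\,\nu(\mathcal T).
\]
It remains to show that $\nu(\mathcal T)\le C\e\K$.

\smallskip\noindent\textbf{Step 2: Decay in regular boxes.}
Let $\Sigma_P=S(P)/w(P)$, taken to be $0$ if $w(P)=0$. Let $\xi_P$ be the Lebesgue mean of $\xi$ on $P$. A box $P\subset\Omega$ of generation $k$ is \emph{regular} if:
\begin{enumerate}
\item[(a)] $k\ge J$ and, summing over its descendants $P''$ of generation $k+J$,
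\[
\sum_{P''}\Big(w(P'')|\Sigma_{P''}-\Sigma_P|^2+|P''|\,|\xi_{P''}-\xi_P|^2\Big)\le\frac{w(P)}J;
\]
\item[(b)] either $k\ge k_0$ or $v^2\rho(P)\le w(P)/J$.
\end{enumerate}
We claim that there is $C_\kappa\ge1$, independent of $b$, such that the following holds for $J$ large, depending only on $n,p,\gamma,b,\kappa,F_0$. If $P$ is tense and regular, and a child $P'$ meets its core, then
\begin{equation}\label{decay}
\mathcal D(P')\le C_\kappa b^{-2}\mathcal D(P).
\end{equation}

To see this, take any sequence of such pairs $P',P$ with $J\to\infty$. The solutions, potentials and grids may vary along the sequence. It suffices to bound $\limsup\mathcal D(P')/\mathcal D(P)$ along a subsequence.

Let $P$ have duration $\delta$ and side $\ell$, and rescale it to the unit cube. With $c=|P|/\mathcal D(P)$, multiply $w,S,j,\rho,\xi$ by $c$, $c$, $c\ell/\delta$, $c\ell^2/\delta^2$, $\sqrt c$, respectively. Keeping the same names, we have $\int(w+\rho)=1$ and
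\begin{equation}\label{resc}
\begin{gathered}
\partial_t\rho+2\dv j=0,\qquad\partial_tj+2\dv S-\tfrac12\hbar^2\nabla\Delta\rho=-2\delta Fj,\\
\hbar\nabla\sqrt\rho=\re\xi,\qquad j=\sqrt\rho\,\im\xi,\qquad|\xi|^2\le w,
\end{gathered}
\end{equation}
where $\hbar=\delta/\ell^2\le1$. As $\delta\le b^{-J}$, the magnetic term tends to $0$ in $L^1$.

Along a subsequence, $P'$ has a fixed position, $\Sigma_P\to\Sigma$, and $w$ converges weakly in the open cube to a measure $w_\infty$ of mass at most $1$. By (a), $S\rightharpoonup\Sigma w_\infty$, and we may assume that $\xi$ converges weakly in $L^2$ to a constant $G+iG'$ with $G,G'\in\R^n$.

The second smallest eigenvalue of a nonnegative $n\times n$ matrix is at most $\frac1{n-1}$ times its trace. Since $P$ is tense, $\Sigma_P$ therefore has two eigenvalues that are at most $-(\frac\alpha n-\frac\gamma{n-1})/(1+\gamma)<0$. So the symmetric matrix $\Sigma$ has rank at least two.

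If $k<k_0$ along a subsequence, then $\rho\to0$ and $j\to0$ in $L^1$, by (b). Otherwise $\hbar=1$. In that case $\rho$ is bounded in $L^1_tW^{1,1}_x$ and $\partial_t\rho$ is bounded in $L^1_tW^{-1,1}_x$, so $\rho$ is precompact in $L^1$ by the Aubin--Lions lemma \cite[Corollary 4]{Simon}. Thus, along a subsequence, $\sqrt\rho\to U$ in $L^2$, with
\[
\nabla U=G,\qquad j\rightharpoonup UG',\qquad\partial_tU^2=-2G\cdot G' .
\]
The gradient of the last identity is $G\,\partial_tU=0$. So $U$ is independent of $t$ if $G\ne0$, and the identity itself shows the same if $G=0$. Being affine with $\norm U_2\le1$, it satisfies $U\le C$.

In both cases $\partial_tj$ and $\hbar^2\nabla\Delta\rho$ tend to $0$ as distributions, and the contribution of $\rho$ to $\limsup\mathcal D(P')/\mathcal D(P)$ is at most $Cb^{-n}$. By \eqref{resc}, $\Sigma\nabla w_\infty=0$. So $w_\infty$ is invariant, inside the cube, under translations along a two dimensional plane. The closure of $P'$ has at least $(\kappa b)^2/C$ disjoint translates along this plane in the open cube. Hence $w_\infty(\overline{P'})\le C(\kappa b)^{-2}$, and \eqref{decay} follows.

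Fix $b$ so large that $C_\kappa\le b^{(2-d)/2}$, and then fix $J$.

\smallskip\noindent\textbf{Step 3: Exceptional sets.}
We discard four sets, each of $\nu$-measure at most $C\e\K$ when $\eta$ is small.

First discard the points of $I\times\mathcal O$ at which one of the inequalities
\begin{equation}\label{typ}
|u|^{1/a}\ge v,\qquad\mathsf M(\nabla|u|)\le\e^{-1/2}|u|^{1+1/a}
\end{equation}
fails. Since $2+2/a=p+1$, their $\nu$-measure is at most $3v^2m+C\e\K$, and \eqref{vm} applies. For each remaining point $z$, define $k(z)\ge k_0$ by
\[
\ell_{k(z)+1}<|u(z)|^{-1/a}\le\ell_{k(z)} .
\]
This does not depend on the translation of the grids.

Second, discard $z$ if it lies outside the core of $P_k(z)$ for $k=k(z)$, or for more than $\e_0k(z)$ indices $k<k(z)$. Translate the grids by a uniformly distributed vector in a box of generation $0$. For each $k$, the point $z$ misses the core with probability at most $2(n+1)\kappa$. By Markov's inequality, it is discarded with probability at most $\e$. By Fubini's theorem, we can fix a translation for which the discarded set has $\nu$-measure at most $\e\K$.

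Third, discard the boxes that violate (b). Summing over the maximal ones, we see that their union has $w$-measure at most $3Jv^2m$.

Finally, $\Sigma_{P_k(z)}$ and $\xi_{P_k(z)}$ are martingales in $L^2(\Omega,w)$ and $L^2(\Omega)$, respectively, with squared norms at most $C\K$. By orthogonality of increments, the left sides in (a), summed over all boxes, total at most $CJ\K$. So the sum of $w(P)$ over the boxes violating (a) is at most $CJ^2\K$. We discard the points that lie in more than $J^2/\e$ such boxes.

\smallskip\noindent\textbf{Step 4: Almost no point of $\mathcal T$ remains.}
Let $z=(t,x)\in\mathcal T$ be a remaining point, and put $k=k(z)$ and $P=P_k(z)$. Constants in this step may depend on $\e,b,J$, but not on $\eta$. The bound \eqref{decay} applies to all but at most $\e_0k+J^2/\e$ of the ancestors of $P$. Hence
\begin{equation}\label{up}
\mathcal D(P)\le2\K\,(C_\kappa b^{-2})^k\,b^{4(\e_0k+J^2/\e)}\le C\K b^{-dk}\le C\K(\ell_k/R)^d .
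\end{equation}

For a.e.\ $z$, the mean of $|u(t)|$ over $B(x,r)$ differs from $|u(z)|$ by at most $C_nr\,\mathsf M(\nabla|u|)(z)$. Take $r=c|u(z)|^{-1/a}$, with $c=c(\e)\le\kappa/2$ small. By \eqref{typ}, the mean is at least $|u(z)|/2$. As $n-2a=2s$, we get $\int_{B(x,r)}\rho(t)\ge\ell_k^{2s}/C$.

Since $z$ lies in the core of $P$, there is a spatial cutoff equal to $1$ on $B(x,r)$, supported in the spatial cube of $P$, with gradient at most $C/\ell_k$. The continuity equation and $\delta_k=\ell_k^2$ give
\[
\ell_k^{2s}\le C\int_{B(x,r)}\rho(t)\le C\Big(\frac{\rho(P)}{\ell_k^2}+\frac1{\ell_k}\iint_P|j|\Big)\le C\mathcal D(P).
\]
Combining this with \eqref{up} and $\ell_k\le1/v\le1/R$, we find
\[
1\le C\K R^{2s-2d}=C\K R^{s-3}\le C\eta .
\]
This is impossible for small $\eta$. Hence $\nu(\mathcal T)\le C\e\K$.\qed

\section{Proof of Theorem \ref{main}}\label{S:4}
Write $M=M[u_0]$ and $E=E_A[u_0]$.

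\subsection{Global Existence}
If $K(t)=K_*$, then \eqref{GN} gives $E\ge E_*$. So $K(t)-K_*$ keeps its sign, and the solution is global when this sign is negative. When it is positive,
\begin{equation}\label{Nlow}
N(t)=K(t)-2E>\frac{K_*}\alpha+2(E_*-E).
\end{equation}

\subsection{Blow-Up}
Assume $K(0)>K_*$ and \eqref{small}. If the variance is finite, then Lemma \ref{trap} and \eqref{Nlow} bound the right side of \eqref{vir} by $2\alpha(E-E_*)<0$. So the lifespan is bounded.

Now let $|F|\le F_0$ outside a ball, and suppose that $u$ exists on $[0,\infty)$. Negative times are handled by passing to $\bar u(-t)$ and $-A$. Constants may now depend on $M$, $E$ and the field.

Fix a smooth nondecreasing $\vartheta_0$ with $\vartheta_0'\le1$, equal to $0$ on $(-\infty,0]$ and to $\pi/2$ near $+\infty$. For small $\e>0$ and large $R_1$, put
\[
\vartheta=\vartheta_0\big(\e\log(|x|/R_1)\big),\qquad\theta=\cos^2\vartheta,\qquad\phi=\sin\vartheta,\qquad v=u\cos\vartheta .
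\]
Then $-\e\le r\partial_r\theta\le0$. The function $\phi$ is admissible in Lemma \ref{avg} for every $R\le R_1/2$, and then $\mathcal O\subset\{|x|\ge R_1/2\}$. Let
\[
\V(t)=\int\psi\rho\,dx,\qquad\psi(x)=\int_0^{|x|}r\theta(r)\,dr .
\]
Thus $\V\ge0$ and $\V'=2\int\theta x\cdot j$, so $|\V'|\le C_\e R_1\sqrt{MK}$. The current of $v$ is $\theta j$, and $K[v]=\int\theta\mu+O(R_1^{-2})$. Since $\alpha<n$, the identity \eqref{mom} with $X=\theta x$ gives
\begin{equation}\label{loc}
\begin{split}
\tfrac14\V''&\le\int\theta(\mu-\alpha\nu)+T[v]+\e N+CR_1^{-2}\\
&\le Z+\frac\alpha\gamma\int\phi^2(\gamma\nu-\mu)+\e N+CR_1^{-2},
\end{split}
\end{equation}
where
\[
Z=2\alpha E-(\alpha-1)K[v]+T[v]-\alpha\Big(1-\frac1\gamma\Big)\int\phi^2\mu .
\]
By the first part of Lemma \ref{trap} and $N=K-2E$, there is $c_0>0$ such that
\begin{equation}\label{Z}
Z\le C-c_0(K+N).
\end{equation}

\smallskip\noindent\textbf{Step 1: The kinetic energy is bounded on average.}
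For $t_0\ge\frac32$ let $Y(r)=\int_{|t-t_0|\le r}(K+N)\,dt$. Given $\frac12\le r<r'\le\frac32$, take
\[
I=[t_0-r',t_0+r'],\quad h=\frac{r'-r}2,\quad\K=Y(r'),\quad m=M,\quad R=\frac{R_1}2=h\sqrt{\eta\K/M}.
\]
Let $\chi$ equal $1$ for $|t-t_0|\le r$ and decrease linearly to $0$ at $|t-t_0|=r+h$. Because $3-s>2$, the hypotheses of Lemma \ref{avg} hold once $\K\ge C_\eta h^{-C}$. In that case we integrate \eqref{loc} against $\chi$ and use \eqref{Z}. Since $|\int\chi'\V'|\le C_\e\sqrt\eta\,\K$, we obtain
\[
c_0Y(r)\le C+(C\e+C_\e\sqrt\eta)\,Y(r').
\]
Choose $\e$ and then $\eta$ small. Whatever the size of $\K$, we conclude that
\begin{equation}\label{iter}
Y(r)\le\tfrac12Y(r')+C(r'-r)^{-C}.
\end{equation}
Iterating along $r_i=\frac32-\lambda^i$, with $\lambda<1$ close to $1$, gives $Y(\frac12)\le C$ uniformly in $t_0$. From now on, $\K$ denotes a fixed bound for $\int_I(K+N)$ over all intervals $I\subset[0,\infty)$ of length at most $3$.

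\smallskip\noindent\textbf{Step 2: The sign of $Z$.}
Let $\delta=\alpha(E_*-E)>0$. We claim that, for $m$ small and $R_1$ large,
\begin{equation}\label{Zneg}
\int_{|x|\ge R_1/2}\rho(t)\le m\quad\Longrightarrow\quad Z(t)\le-\delta .
\end{equation}
By \eqref{Z}, we only need to consider times at which $K(t)$ is below a fixed constant. At such times, the H\"older and Sobolev inequalities show that $N[u]-N[v]$ is uniformly small when $m$ is small. Also $K[v]\le K[u]+CR_1^{-2}$. Hence $E_A[v]\le E_*$ and, by \eqref{Nlow}, $N[v]\ge K_*/\alpha$. The second part of Lemma \ref{trap} gives $Z\le2\alpha E-(\alpha-1)K_*=-2\delta$.

\smallskip\noindent\textbf{Step 3: Contradiction.}
Choose a new $\e$, small compared with $\delta/\K$, and let $\eta$ be given by Lemma \ref{avg}. Put $h=\frac12$. Fix $R\ge1/\eta$ with $\K\le\eta R^{3-s}$. Then fix $m$ so small that $mR^2\le\eta h^2\K$ and \eqref{Zneg} holds. We let $R_1\to\infty$.

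As in \cite{DWZ}, the continuity equation tested against a cutoff gives
\[
\int_{|x|\ge R_1/2}\rho(t)\le\int_{|x|\ge R_1/4}|u_0|^2+\frac{C(t+1)\sqrt{M\K}}{R_1}.
\]
So there is $\tau>0$ such that, with $t_1=\tau R_1$ and $R_1$ large, the left side is at most $m$ on $[0,t_1+3]$. For each integer $2\le k<t_1+1$, apply Lemma \ref{avg} on $I=[k-\frac32,k+\frac32]$ with
\[
\chi(t)=(1-|t-k|)_+(1-t/t_1)_+ .
\]
Summing over $k$, and estimating the part $t\le2$ directly, we get
\[
\int_0^{t_1}(t_1-t)\int\phi^2(\gamma\nu-\mu)\,dx\,dt\le\e\K t_1^2+C\K t_1 .
\]
By dominated convergence, $\V(0)=o(R_1^2)$ and $\V'(0)=o(R_1)$. Taylor's formula, \eqref{loc} and \eqref{Zneg} now yield
\[
0\le\tfrac14\V(t_1)\le\Big(-\frac\delta2+C\e\K+o(1)\Big)t_1^2 .
\]
This contradicts the choice of $\e$.\qed

\subsection{Proof of Corollary \ref{bounded}}
Suppose that $u$ exists on $[t_0-\frac32,t_0+\frac32]$. Since $E\le0$, we have $\gamma N-K\ge\frac{\gamma-1}2(K+N)$. Apply Lemma \ref{avg} as in Step 1, with $\phi\equiv1$ and with $M_0$ in place of $M$. It gives \eqref{iter} directly, with constants depending only on $n,p,\norm F_\infty,M_0$. Hence $Y(\frac12)\le C$. On the other hand $K+N\ge\max(2|E|,K_*)$, and $K_*\to\infty$ as $M\to0$. This is a contradiction if $C_0$ is large.\qed

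\section{Proof of Theorem \ref{sharp}}\label{S:5}
Let $r=|x|$. We say that $b>0$ \emph{supports a standing wave} if there are a smooth $\lambda\in L^n(\R)$ with $\lambda\ge0$, $\lambda\not\equiv0$, $|\lambda'|\le b$, a number $\omega>0$, and a positive radial $U\in H^1$ such that
\begin{equation}\label{rad}
-\Delta U+VU+\omega U=U^p,\qquad V=\frac{\lambda(\log r)^2}{r^2},\qquad\int(|\nabla U|^2+VU^2)<N[U].
\end{equation}

\subsection{From Radial Potentials to Magnetic Fields}

\begin{lemma}\label{real}
If $b$ supports a standing wave and $b'>b$, then there is a divergence free $A\in C_c^\infty$ with $\norm{|x|^2B_\tau}_\infty<b'$ for which \eqref{eq} has a standing wave of negative energy and finite variance.
\end{lemma}

\begin{proof}
All scalar functions in this proof are real and invariant under rotations of the $(x_1,x_2)$-plane. Let $\varrho=(x_1^2+x_2^2)^{1/2}$. For $\Lambda\in C_c^\infty(\{\varrho>0\})$ put
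\[
A=\frac\Lambda{r\varrho}(-x_2,x_1,0,\dots,0).
\]
Then $\dv A=0$ and $x\cdot A=0$, so $|x|B_\tau=x\cdot\nabla A+A$ and $|x|^2|B_\tau|=|r\partial_r\Lambda|$. On invariant functions, $\Delta_A=\Delta-\Lambda^2/r^2$.

Let $\chi\in C_c^\infty(\R;[0,1])$ equal $1$ near $0$, and set
\[
\Lambda_\e=\lambda(\log r)\,\chi(\e\log r)\,\big(1-\chi(\varrho/(\e r))\big).
\]
As $\e\to0$, we have $|r\partial_r\Lambda_\e|\le b+O(\e)$ and $V_\e=\Lambda_\e^2/r^2\to V$ in $L^{n/2}$.

The operator $\mathcal L=-\Delta+V+\omega-pU^{p-1}:H^1\to H^{-1}$ is symmetric and Fredholm of index zero. Let $\mathcal Z$ be its kernel. Elements of $\mathcal Z$ are smooth away from the origin, and by unique continuation no nonzero element vanishes on an open set. Fix a nonzero $\zeta\ge0$ in $C_c^\infty(\{\varrho>0,\ V>0\})$. The form $\int\zeta z^2$ is positive definite on $\mathcal Z$. So $(\varphi,z)\mapsto\mathcal L\varphi+\zeta z$ is an isomorphism from $\mathcal Z^\perp\times\mathcal Z$ onto $H^{-1}$. It is the derivative in $(\varphi,z)$, at $(0,0,V)$, of the $C^1$ map
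\[
(\varphi,z,W)\mapsto\Big(-\Delta+W+\frac{\zeta z}U+\omega\Big)(U+\varphi)-|U+\varphi|^{p-1}(U+\varphi),\qquad W\in L^{n/2}.
\]
The implicit function theorem gives zeros $(\varphi_\e,z_\e,V_\e)$ with $(\varphi_\e,z_\e)\to0$.

For small $\e$, we have $\Lambda_\e=\lambda(\log r)>0$ near the support of $\zeta$. Hence $\Lambda=(\Lambda_\e^2+r^2\zeta z_\e/U)^{1/2}$ is smooth and $|r\partial_r\Lambda|\le b+o(1)$. For the corresponding $A$, the function $e^{i\omega t}(U+\varphi_\e)$ solves \eqref{eq}. Its energy is negative for small $\e$, by \eqref{rad}. It decays exponentially, because $\omega>0$ and $A$ has compact support.
\end{proof}

\subsection{Radial Solutions With Negative Energy}
The solutions we seek resemble those of \cite{AMN}, which concentrate on spheres. We detect them by comparing the least action at two frequencies.

\begin{lemma}\label{crit}
Let $0\le\lambda_1<\lambda_2$, $\kappa_0=\frac{n-2}2$ and $\kappa_i=(\lambda_i^2+\kappa_0^2)^{1/2}$ for $i=1,2$. Suppose that
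\[
\Gamma=(2a-1)\log\kappa_2-a\log(\kappa_1^2+\pi^2)-\log(a+1)-3>0 .
\]
Then every $b>2s(\lambda_2-\lambda_1)/\Gamma$ supports a standing wave.
\end{lemma}

\begin{proof}
Choose $t_1$ with $(\lambda_2-\lambda_1)/b<t_1<\Gamma/(2s)$. Choose $L>0$ such that $e^{2(1-s)L}\kappa_0^{2a+1}\ge\kappa_2^{2a+1}$. Take $0\le\lambda\in C_c^\infty(\R)$ with $|\lambda'|\le b$, such that $\lambda=\lambda_2$ on $[-L,0]$ and $\lambda\le\lambda_1$ on $[t_1,\infty)$.

Write a radial function as $U=r^{-\kappa_0}v(\log r)$. Up to the area of the unit sphere, $\int(|\nabla U|^2+VU^2+\omega U^2)$ and $\int|U|^{p+1}$ become
\[
\mathcal Q_\omega=\int\big(v'^2+(\kappa_0^2+\lambda^2+\omega e^{2t})v^2\big)dt,\qquad\mathcal N=\int e^{(1-s)(p-1)t}|v|^{p+1}dt .
\]
Let $d(\omega)=\inf_{v\ne0}\mathcal Q_\omega^{a+1}/\mathcal N^a$. The radial subspace of $H^1$ embeds compactly in $L^{p+1}$ \cite{Strauss}. So the infimum is attained at a positive solution $U$ of the equation in \eqref{rad}, for which $\mathcal Q_\omega=\mathcal N$.

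The function $d^{1/(a+1)}$ is concave, so $d$ is locally Lipschitz. At a point of differentiability,
\[
\frac{\omega d'(\omega)}{d(\omega)}=(a+1)\frac{\omega\int U^2}{\int U^{p+1}} .
\]
If this exceeds $1$, then $\int(|\nabla U|^2+VU^2)<\frac a{a+1}\int U^{p+1}=N[U]$, as required. It is therefore enough to find $\omega_1<\omega_2$ with $d(\omega_1)/\omega_1<d(\omega_2)/\omega_2$.

Take $\omega_2=\kappa_2^2$. Let $W(t)=\kappa_0^2$ for $t<-L$, and $W(t)=\kappa_2^2\max(1,e^{2t})$ for $t\ge-L$. This is a nondecreasing minorant of $\kappa_0^2+\lambda^2+\omega_2e^{2t}$. Hence
\[
v(t)^2\sqrt{W(t)}\le\int_t^\infty2|vv'|\sqrt W\le\mathcal Q_{\omega_2}.
\]
Using also $\int Wv^2\le\mathcal Q_{\omega_2}$, the choice of $L$, and $2(1-s)<2a+1$, we get
\[
\mathcal N^a\le\mathcal Q_{\omega_2}^{a+1}\sup_t\big(e^{2(1-s)t}W(t)^{-a-\frac12}\big)=\mathcal Q_{\omega_2}^{a+1}\kappa_2^{-2a-1}.
\]
Thus $d(\omega_2)/\omega_2\ge\kappa_2^{2a-1}$.

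Next take $\omega_1=(\kappa_1^2+\pi^2)e^{-2t_1-2}/a$. Since $\Gamma>0$ and $a>\frac12$, we have $\omega_1<\kappa_1^2+\pi^2<\omega_2$. Let $v=\sin\pi(t-t_1)$ on $[t_1,t_1+1]$ and $v=0$ elsewhere. Then
\[
\mathcal Q_{\omega_1}\le(\kappa_1^2+\pi^2)\Big(1+\frac1a\Big)\int v^2,\qquad\mathcal N^a\ge e^{2(1-s)t_1}\Big(\int v^2\Big)^{a+1},
\]
the latter by H\"older's inequality. Since $2st_1<\Gamma$,
\[
\frac{d(\omega_1)}{\omega_1}\le e^3(a+1)(\kappa_1^2+\pi^2)^ae^{2st_1}<\kappa_2^{2a-1}.\qedhere
\]
\end{proof}

\subsection{Choice of Parameters}
Let $\e=(\log n/n)^{1/3}$, $\lambda_1=\kappa_0(1-\e)$ and $\lambda_2=\kappa_0(1+\e)$. Uniformly in $s$, as $n\to\infty$,
\[
\Gamma=a\log\frac{2+2\e+\e^2}{2-2\e+\e^2}+O(\log n)=n\e\big(1+O(\e^2)\big),
\]
while $\lambda_2-\lambda_1=(n-2)\e$. Lemmas \ref{crit} and \ref{real} give the theorem for all $n\ge n_0$, where $n_0$ is an absolute constant.

For $n<n_0$, it suffices to show that some $b\le Cs$ supports a standing wave. If $n\ge4$ or $s\le\frac12$, then $2a-1\ge1$. In that case take $\lambda_1=0$ and $\lambda_2$ so large, depending only on $n_0$, that $\Gamma\ge1$. The remaining case, $n=3$ and $\frac12<s<1$, is treated in Appendix \ref{app}.\qed

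\appendix
\section{Standing Waves in 3 Dimensions}\label{app}
For $n=3$, the bound in Lemma \ref{crit} degenerates as $p\to5$. We show directly that a single $b$ supports a standing wave for all $3\le p<5$.

Let $\varphi$ be a constant multiple of a smooth positive function that equals $e^{-|y|}$ for $|y|\ge\frac12$. Take the constant so large that $\varphi\ge2$ and $\varphi''-\varphi+\varphi^3>0$ on $[-1,1]$. Modify $\varphi$ on $(-\infty,-1)$ so that it stays smooth, is convex there, and equals $\frac{11}{10}$ near $-\infty$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For large $R$ define
\[
U=\varphi(r-R)\,(R/r)^{\chi(r-R)},\qquad V=\frac{\Delta U}U-1+U^{p-1}.
\]
Then $U$ solves the equation in \eqref{rad} with $\omega=1$.

The function $V$ is positive for all $3\le p\le5$. For $r\le R-1$, this holds because $\Delta U\ge0$ and $U>1$. For $|r-R|\le1$, it holds because $U=\varphi(r-R)+O(1/R)$ in $C^2$. For $r\ge R+1$, we have $\Delta U=U$, so $V=U^{p-1}$.

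Since $\frac23(\frac{11}{10})^4<1$, we have, uniformly in $p\in[3,5]$,
\[
\int(|\nabla U|^2+VU^2)-N[U]=\int\Big(\frac{p-1}{p+1}U^{p+1}-U^2\Big)\le-cR^3+CR^2 .
\]
Fix $R$ so that this is negative. The function $\lambda(\log r)=r\sqrt V$ is smooth, is a multiple of $r$ near $r=0$, and decays exponentially in $r$ together with its derivative. So $\lambda\in L^3(\R)$, and $\lambda'$ is bounded uniformly in $p\in[3,5]$. This completes the proof of Theorem \ref{sharp}.

\begin{thebibliography}{99}
\bibitem{AMN} A. Ambrosetti, A. Malchiodi, W.-M. Ni, \emph{Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres, Part I}, Comm. Math. Phys. 235 (2003).
\bibitem{AR} A. Arroyo-Rabasa, \emph{An elementary approach to the dimension of measures satisfying a first-order linear PDE constraint}, arXiv:1812.07629.
\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, arXiv:1811.01847.
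\bibitem{CE} T. Cazenave, M. J. Esteban, \emph{On the stability of stationary states for nonlinear Schr\"odinger equations with an external magnetic field}, Mat. Apl. Comput. 7 (1988).
\bibitem{CMR} M. Czubak, I. Miller, S. Roudenko, \emph{Dichotomy results for the electromagnetic Schr\"odinger equation}, arXiv:2412.20239.
\bibitem{dB} A. de Bouard, \emph{Nonlinear Schroedinger equations with magnetic fields}, Differential Integral Equations 4 (1991).
\bibitem{Dinh} V. D. Dinh, \emph{The 3D nonlinear Schr\"odinger equation with a constant magnetic field revisited}, arXiv:2201.02690.
\bibitem{DWZ} D. Du, Y. Wu, K. Zhang, \emph{On blow-up criterion for the nonlinear Schr\"odinger equation}, arXiv:1309.6782.
\bibitem{FV} L. Fanelli, L. Vega, \emph{Magnetic virial identities, weak dispersion and Strichartz inequalities}, Math. Ann. 344 (2009).
\bibitem{Half} \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, preprint, arXiv:2612.14554.
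\bibitem{Garcia} A. Garcia, \emph{Magnetic virial and applications to blow up for Schr\"odinger and wave equations}, arXiv:1103.4725.
\bibitem{GR} J. M. Gon\c calves Ribeiro, \emph{Finite time blow-up for some nonlinear Schr\"odinger equations with an external magnetic field}, Nonlinear Anal. 16 (1991).
\bibitem{HR07} J. Holmer, S. Roudenko, \emph{On blow-up solutions to the 3D cubic nonlinear Schr\"odinger equation}, Appl. Math. Res. Express (2007).
\bibitem{HR10} J. Holmer, S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3d NLS equation}, arXiv:0906.0203.
\bibitem{KL} T. F. Kieffer, M. Loss, \emph{Non-linear Schr\"odinger equation in a uniform magnetic field}, arXiv:2010.12961.
\bibitem{Simon} J. Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. 146 (1987).
\bibitem{Strauss} W. A. Strauss, \emph{Existence of solitary waves in higher dimensions}, Comm. Math. Phys. 55 (1977).
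\bibitem{W} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{Yang} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.
\end{thebibliography}

\end{document}
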